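\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\APL}{A_{PL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}\hspace{2mm}}
\newcommand{\pf}[1][Proof]{\par\medskip\noindent{\it #1}.\hspace{2mm}}
\newcommand{\eop}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\LARGE Cohomological splitting of Hamiltonian fibre bundles\\[4pt]
over an arbitrary base}\\[10pt]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the rational homology of the fibre of a Hamiltonian fibre bundle injects into that of the total space. The base is arbitrary. The fibre may be any closed symplectic manifold, or any geometrically bounded one if the structure group has compact support. For closed fibres this is the c-splitting conjecture of Lalonde and McDuff. Over $S^2$ it removes the semi-positivity and finiteness assumptions from Lu's theorem on Hamiltonian loops with compact support. The main step is to sweep out the rational homology of a simply connected space by a family of chains of spheres. An example shows that geometric boundedness cannot be omitted.
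\end{abstract}

\section{Introduction}

A loop $\phi$ of diffeomorphisms of a manifold $V$ sweeps each cycle into a cycle of one more dimension, and so defines a map $\partial_\phi:H_*(V,\Q)\to H_{*+1}(V,\Q)$. Call a fibration {\it c-split} if the rational homology of its fibre injects into that of its total space. By the Wang sequence, $\partial_\phi=0$ exactly when the bundle $P_\phi\to S^2$ with clutching function $\phi$ is c-split. Starting from Seidel's work [Se], Lalonde, McDuff and Polterovich [LMP] proved this for Hamiltonian loops on closed symplectic manifolds under a monotonicity assumption, which McDuff [Mc] later removed.

Lalonde and McDuff then asked whether every Hamiltonian fibre bundle with closed fibre is c-split, whatever its base ([LM, \S1.4]). This is known as the c-splitting conjecture. They proved it when the base has dimension at most three, or is a coadjoint orbit, a product of spheres with at most three circle factors, or a complex blow-up of a product of projective spaces. It holds over every base if the structure group is a compact Lie group ([AB], [Ki]) or if the fibre satisfies the hard Lefschetz condition ([Bl]; see [Ha] for an extension). More recently Abouzaid--McLean--Smith [AMS] and Bai--Xu [BX] obtained the splitting over $S^2$ with integer coefficients. After Hyvrier [Hy] and Bai--Pomerleano [BP], Bai--Pomerleano--Xu [BPX] treated stably rational projective bases, and monotone bases having a nonzero genus zero Gromov--Witten invariant with two point insertions. To our knowledge the conjecture has remained open even for bases of dimension four.

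The noncompact case was first studied by Lu. Theorem 6.1 of [Lu1] says that $\partial_\phi=0$ for every loop in the group $\Ham^c(V,\omega)$ of a geometrically bounded symplectic manifold of dimension $2n$, provided that
\begin{equation}\label{lu}
\begin{array}{l}
\pi_2(V)/(\ker\omega\cap\ker c_1)\ \mbox{is finitely generated, and}\\[2pt]
\omega(A)\le 0\ \mbox{for all $A\in\pi_2(V)$ with $2-n\le c_1(A)<0$.}
\end{array}
\end{equation}
In [Lu2] he constructed virtual moduli cycles on geometrically bounded manifolds and remarked that they could be used to generalize [Lu1].

In this paper we prove (Theorem 6.1) that {\it for every geometrically bounded symplectic manifold $(V,\omega)$, closed or not, every fibre bundle with structure group $\Ham^c(V,\omega)$ is c-split.} For closed $V$ this settles the conjecture of Lalonde and McDuff. For the base $S^2$ it is Lu's theorem without (\ref{lu}). The statement becomes false if one drops the compactness of the supports, drops geometric boundedness, or replaces $\Q$ by a finite field. We do not study torsion in the special case of loops on noncompact manifolds.

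The proof in [BPX] uses rational curves in the base. A general base $B$ has none, so we map to it a manifold which has many. One may assume that $B$ is simply connected. We construct a family $Y\to X$ of chains of rational curves over an open K\"ahler manifold and a map $f:Y\to B$ which is onto in rational homology, and which contracts both a section and one smooth fibre (Theorem 4.1). Over the contracted fibre the pullback bundle is $\PP^1\times V$. The moduli space of spheres in the class $[\PP^1\times pt]$ then carries the cohomology of $V$ from the contracted section to the whole pullback bundle. This last step is a version with many parameters of the degeneration of $\PP^1\times V$ to $P_\phi\cup P_{\phi^{-1}}$ used in [LMP], [Mc] and [AMS].

The new part is the construction of $f$. Nodal discs in $B$ form a fibration over the Borel construction of the free loop space of $B$. Because a node may be inserted next to the boundary of a disc, this fibration is c-split along the copy of $\PP^\infty$ given by the rotations of one constant loop. We show that this forces it to have enough homology over all the constant loops. The tools are the model of Vigu\'e-Poirrier and Burghelea [VB], the contraction behind Goodwillie's theorem on periodic cyclic homology [Go], and a Zariski density argument in $\pi_2(B)$ suggested by the shift operators of equivariant quantum cohomology (cf.\ [BMO]). For a different purpose, signed families of spheres are used to sweep out four-dimensional classes in [HW].

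The paper is arranged as follows. \S2 contains definitions and elementary lemmas. One of them allows us to quote the virtual fundamental class for closed manifolds only. In \S3 we study fibrations over the free loop space, and in \S4 we construct the family $Y$. These two sections use no symplectic geometry. The holomorphic curve argument is in \S5. The main theorem and its corollaries are in \S6. The Appendix gives a Hamiltonian loop with compact support and $\partial_\phi\ne0$ on an open six-manifold satisfying (\ref{lu}).

\section{Definitions and Lemmas}

Homology and cohomology have rational coefficients unless others are shown. A fibration $E$ with fibre $\Gamma$ is thus c-split if and only if $H^*(E)\to H^*(\Gamma)$ is onto. We write $\PP^m$ for complex projective space. The manifold $V$ is connected and has no boundary, and $p$ denotes the projection of any product onto its $V$-factor.

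\head{Definition 2.1.}{\it $(V,\omega)$ is {\rm geometrically bounded} (g.bounded) if it has an almost complex structure $J_V$ and a complete Riemannian metric, with sectional curvature bounded above and positive injectivity radius, such that
$$\omega(\xi,J_V\xi)\ge\alpha_0|\xi|^2,\qquad |\omega(\xi,\eta)|\le\beta_0|\xi||\eta|$$
for some constants $\alpha_0,\beta_0>0$ and all tangent vectors $\xi,\eta$.}

\medskip
Every closed symplectic manifold is g.bounded. Besides completeness we use only the following consequence of the definition.

\head{Lemma 2.2}([Sik, Proposition 4.3.1]). {\it There are $r_0,c_0>0$ with the following property. Let $h:S\to V$ be a nonconstant $J_V$-holomorphic map from a compact connected Riemann surface. If $v\in h(S)$ and $h(\partial S)$ misses the ball of radius $r_0$ about $v$, then the part of $h$ in this ball has $\omega$-area at least $c_0$.}

\medskip
Let $\Ham^c(V,\omega)$ be the group of time-one maps of Hamiltonians with compact support. It has its usual topology, in which a neighbourhood of the identity is parametrized by small generating functions with compact support. It is path connected, and the elements of a compact subset of it are supported in one compact subset of $V$.

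\head{Definition 2.3.}{\it A {\rm Hamiltonian fibre bundle} is a locally trivial bundle $P\to B$ with fibre $V$ and structure group $\Ham^c(V,\omega)$.}

\medskip
If $B$ is compact, the transition functions may be taken to be supported in a compact set $K\subset V$, and then $P$ contains $B\times(V\setminus K)$. For closed $V$ we take $K=V$.

Suppose that $B$ is the interior of a compact manifold with boundary over which $P$ is defined. By mollifying generating functions we may take the transition functions to be smooth (cf.\ [LM, Lemma 2.1]). We recall the coupling form ([GLS]). Let $\omega_i$ be $p^*\omega$ in the $i$-th of finitely many trivializations. Then $\omega_k-\omega_i=d\eta_{ik}$, where the one-form $\eta_{ik}$ vanishes on vertical vectors and its coefficients are the Hamiltonians of the partial derivatives of the transition function. These Hamiltonians are normalized by compact support, or by mean value zero if $V$ is closed, so the $\eta_{ik}$ form a cocycle. For a partition of unity $\{\rho_k\}$ the local expressions $\omega_i+d\sum_k\rho_k\eta_{ik}$ define a closed two-form $\tau$ on $P$ which restricts to $\omega$ on each fibre.

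Fix $b_0\in B$, and let one of the $\rho_k$ be equal to $1$ near $b_0$. Tame complex structures form a contractible space. Hence, after enlarging $K$, there are a smooth family $J^{v}$ of tame almost complex structures on the fibres and a trivialization of $P$ over a neighbourhood $B_0$ of $b_0$ such that
\begin{equation}\label{prod}
\tau=p^*\omega\quad\mbox{and}\quad J^v=J_V\qquad\mbox{on $B_0\times V$ and on $B\times(V\setminus K)$.}
\end{equation}

The next lemma is the surjection argument of [LM].

\head{Lemma 2.4.}{\it Let $h:Z\to B$ be a map between spaces of the homotopy type of finite connected complexes, with $h^*:H^*(B)\to H^*(Z)$ injective. If $P\to B$ is a Hamiltonian fibre bundle and $h^*P$ is c-split, then $P$ is c-split.}

\pf The spectral sequences have $E_2$-terms $H^*(B)\otimes H^*(V)$ and $H^*(Z)\otimes H^*(V)$, even if $H^*(V)$ has infinite dimension, and the first injects into the second. The second sequence degenerates, since its differentials vanish on both factors. By induction on $r$, the map of $E_r$-terms is injective and $d_r=0$ in the first sequence.\eop

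The same spectral sequence gives the Leray--Hirsch theorem in this setting: if $P$ is c-split, extensions of a basis of $H^*(V)$ form a basis of $H^*(P)$ over $H^*(B)$.

\head{Lemma 2.5.}{\it Let $(N,\Omega)$ be a symplectic manifold with a tame almost complex structure $J$, and let $N_0\subset N$ be open and relatively compact. Then for some ball $U\subset\C^r$ the manifold $(N_0\times U,J\oplus i)$ is isomorphic to an open subset of a closed symplectic manifold $\widehat N$ with a tame almost complex structure.}

\pf Take a compact domain $N_1$ containing $\overline{N_0}$ in its interior. After a small perturbation and a rescaling, $\Omega$ is integral near $N_1$ and still tames $J$. By the existence of universal connections ([NR]) it is the pullback of the Fubini--Study form under a map $N_1\to\PP^m$. Choose also an embedding of $N_1$ in a complex Grassmannian $Gr$ under which the tautological bundle $T$ pulls back to $(TN,J)$. Together these embed $N_1$ in $G=\PP^m\times Gr$. If the symplectic form of $Gr$ is scaled to be small, the product form restricts on $N_1$ to a form taming $J$.

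Choose a complex vector bundle $F\to G$ with $TG\oplus F\cong T\oplus\C^r$ and $r>\dim N$. Let $\widehat N=\PP(F\oplus\C)$, and give it the pullback of the form of $G$ plus a small multiple of a coupling form. Regard $G$ as the zero section. Then $N_1$ is a symplectic submanifold of $\widehat N$, the induced form tames $J$, and the symplectic normal bundle $\nu$ satisfies $TN\oplus\nu\cong TN\oplus\C^r$. So $\nu$ is stably trivial, and hence trivial because $r>\dim N$. In a tubular neighbourhood defined by a symplectic trivialization of $\nu$, the structure $J\oplus i$ is tame along $N_1$, and therefore near $N_1$. Its restriction to a small closed tube around $\overline{N_0}$ extends to a tame structure on $\widehat N$.\eop

\section{Fibrations over the Free Loop Space}

We write $\APL$ for Sullivan's rational polynomial forms and abbreviate ``commutative differential graded algebra'' to cdga. We use the Eilenberg--Moore theorem in the following form (see [FHT, \S\S6, 7, 15]). No finiteness is required of the fibre.

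\head{Lemma 3.1.}{\it Let $E\to Z$ be a fibration with path connected fibre $\Gamma$ over a simply connected space with finite Betti numbers, and let $\cR\to\APL(Z)$ be a minimal Sullivan model. Consider nonnegatively graded differential $\cR$-modules $\cN$ which are free as graded modules, and $\cR$-linear chain maps $\varphi:\cN\to\APL(E)$.
\begin{description}
\item[(i)] $\varphi$ is a quasi-isomorphism if and only if $\cN/\cR^+\cN\to\APL(\Gamma)$ is one.
\item[(ii)] There is such a quasi-isomorphism with $\cN=\cR\otimes H$, where $H=H^*(\Gamma)$, $dH\subset\cR^+\otimes H$ and $\varphi(1\otimes1)=1$.
\item[(iii)] Let $h:Z'\to Z$ be a map from another such space, and let $\cR\to\APL(Z')$ factor through a quasi-isomorphism of cdgas $\cS\to\APL(Z')$. If $\varphi$ is a quasi-isomorphism, so is $\cS\otimes_\cR\cN\to\APL(h^*E)$.
\end{description}}

Let $(B,b_0)$ be a simply connected manifold of the homotopy type of a finite complex, and $m:(\Lambda W,d)\to\APL(B)$ its minimal model. For a line $\ell\in\PP^\infty$ let $S(\ell)$ be its unit circle. Fix a line $\ell_*$ and a point $\zeta_*\in S(\ell_*)$. The Borel construction of the free loop space $LB$ is
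$$\cL=\{(\ell,\gamma)\mid \ell\in\PP^\infty,\ \gamma:S(\ell)\to B\}.$$
The constant loops give an inclusion $i:B\times\PP^\infty\to\cL$. They also give sections of the fibrations $\cL\to\PP^\infty$ and $LB\to B$, so that
$$\pi_1(\cL)=\pi_1(LB)=\pi_1(\Omega B)=\pi_2(B).$$
A tilde will denote a universal cover. The lifts of $i$ are maps $i_e:B\times\PP^\infty\to\widetilde\cL$ indexed by $e\in\pi_2(B)$, where $i_0$ preserves base points. Let $j_e:\PP^\infty\to\widetilde\cL$ be the restriction of $i_e$ to $\{b_0\}\times\PP^\infty$.

Let $u\in\APL^2(\PP^\infty)$ represent the generator of $H^2$. Let $sW$ be a copy of $W$ with degrees lowered by one, and extend $w\mapsto sw$ to a derivation $s$ of $\Lambda(W\oplus sW)$ with $s^2=0$. Choose a basis $a_1,\dots,a_k$ of $W^2$, take variables $t=(t_1,\dots,t_k)$ of degree zero, and define a cdga
\begin{equation}\label{model}
\begin{array}{c}
\cA=\Q[u]\otimes\Lambda(W\oplus sW)\otimes\Q[t],\\[3pt]
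Du=0,\qquad Dw=dw-u\,sw,\qquad D(sw)=-s(dw),\qquad Dt_l=sa_l.
\end{array}
\end{equation}
Without the variables $t$ this is the model of $\cL$ in [VB]. We need to follow all the maps $i_e$ in it at once, so we include a proof.

\head{Lemma 3.2.}{\it There are a quasi-isomorphism $\cA\to\APL(\widetilde\cL)$ and a homomorphism $e\mapsto t(e)$ from $\pi_2(B)$ onto a lattice of rank $k$ in $\Q^k$ with the following property. The composition of this quasi-isomorphism with $i_e^*$ is equal to
$$\epsilon_e:\cA\to\Lambda W\otimes\Q[u],\qquad u\mapsto u,\quad w\mapsto w,\quad sw\mapsto0,\quad t\mapsto t(e),$$
followed by the product model $\Lambda W\otimes\Q[u]\to\APL(B\times\PP^\infty)$.}

\pf {\it Step 1: construction of the map.} Let $Q\to\cL$ be the circle bundle with fibres $S(\ell)$, and $\ev:Q\to B$ the evaluation map. Choose $x\in\APL^1(S^\infty)$ with $dx=u$. Let $Q'$ be the union of the singular complexes of the subspaces $B\times S^\infty$ and $LB\times\{\zeta_*\}$ of $Q$. These meet in a copy of $B$. There is a commutative square
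$$\begin{array}{ccc}
\APL(\cL)\otimes\Lambda x&\longrightarrow&\APL(Q)\\
\downarrow&&\downarrow\\
\bigl(\APL(B\times\PP^\infty)\otimes\Lambda x\bigr)\times_{\APL(B)}\APL(LB)&\longrightarrow&\APL(Q'),
\end{array}$$
in which $x$ goes to zero in $\APL(LB)$ and $\APL(B)$. The horizontal maps are quasi-isomorphisms by the Gysin and Mayer--Vietoris sequences. The left map is onto.

Lift $\ev^*m$ up to homotopy to the upper left corner. The image of this lift in the lower left corner is homotopic to $({\rm pr}_B^*m,\ev_{\zeta_*}^*m)$, because this holds after mapping to $\APL(Q')$. Homotopies out of a Sullivan algebra lift along surjections. So we obtain a lift
$$\mu=\mu_0+x\mu_1:\Lambda W\to\APL(\cL)\otimes\Lambda x$$
of $\ev^*m$ up to homotopy such that
\begin{equation}\label{strict}
\mu_0={\rm pr}_B^*m\ \mbox{ and }\ \mu_1=0\ \mbox{ on }B\times\PP^\infty,\qquad \mu_0=\ev_{\zeta_*}^*m\ \mbox{ on }LB.
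\end{equation}
Since $\mu$ is a map of cdgas, $\mu_0$ is multiplicative, $\mu_1$ is a derivation along $\mu_0$, and $d\mu_0=\mu_0d-u\mu_1$, $d\mu_1=-\mu_1d$. Send $w$ to $\mu_0w$ and $sw$ to $\mu_1w$. Send $t_l$ to the primitive on $\widetilde\cL$ of the closed one-form $\mu_1a_l$ which vanishes at the base point. This defines a cdga map $\cA\to\APL(\widetilde\cL)$. By (\ref{strict}) its composition with $i_e^*$ is as stated, with $t_l(e)=\int_e\mu_1a_l$.

{\it Step 2: the based loop space.} On $\Omega B$ we have $u=0$ and $\mu_0w=0$ for $w\in W$, and the forms $\mu_1w$ are closed. We claim that for $j\ge1$ the pairing
\begin{equation}\label{pair}
W^{j+1}\times(\pi_j(\Omega B)\otimes\Q)\to\Q,\qquad (w,\sigma)\mapsto\int_\sigma\mu_1w
\end{equation}
is perfect. The two spaces have the same dimension. Suppose that $\sigma:S^j\to\Omega B$ pairs to zero with $W^{j+1}$. Then $\sigma^*\mu_1w=-d\eta_w$ for all $w\in W$, with $\eta_w$ linear in $w$. If $\lambda$ is the coordinate of the interval, $w\mapsto d(\lambda x\eta_w)$ is a homotopy from the trivial map to $\sigma^*\mu$. Indeed its values are closed and lie in an ideal of square zero, and $dw$ is decomposable. Hence the adjoint $S^j\times S^1\to B$ of $\sigma$ is null-homotopic in the rationalization $B_\Q$ ([BG]). The collapse $S^j\times S^1\to S^{j+1}$ induces a map $\pi_{j+1}(B_\Q)\to[S^j\times S^1,B_\Q]$ with trivial kernel, since the attaching map of the top cell has trivial suspension. Thus $\sigma$ is torsion, which proves the claim.

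For $j=1$ the claim gives the statement about the lattice. For $j\ge2$, together with the Cartan--Serre theorem ([FHT, \S16]), it shows that $H^*(\widetilde{\Omega B})$ is freely generated by the classes of $\mu_1w$, with $w$ in a basis of $W^{\ge3}$. The differential of $\cA/(u,W)=\Lambda(sW)\otimes\Q[t]$ is given by $Dt_l=sa_l$ alone, so its cohomology is $\Lambda(s(W^{\ge3}))$. Therefore $\cA/(u,W)\to\APL(\widetilde{\Omega B})$ is a quasi-isomorphism.

{\it Step 3.} By (\ref{strict}), Lemma 3.1(i) applies to $\widetilde{LB}\to B$ and the $\Lambda W$-module $\cA/(u)$. It shows that $\cA/(u)\to\APL(\widetilde{LB})$ is a quasi-isomorphism. Apply it again to $\widetilde\cL\to\PP^\infty$ and the $\Q[u]$-module $\cA$.\eop

\head{Proposition 3.3.}{\it Let $E\to\widetilde\cL$ be a fibration with path connected fibre. If $j_e^*E\to\PP^\infty$ is c-split for every $e\in\pi_2(B)$, then $H^*(B)\to H^*(i_0^*E)$ is injective.}

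\pf The space $\widetilde\cL$ is simply connected and has finitely generated homotopy groups. Take a minimal model $\cR\to\cA$, and let $\cN=\cR\otimes H$ be as in Lemma 3.1(ii). For a cdga map $\psi:\cA\to\cS$ write
$$\cN_\psi=\cS\otimes_\cR\cN=\cS\otimes H.$$
By Lemmas 3.1(iii) and 3.2, $\cN_{\epsilon_0}$ computes $H^*(i_0^*E)$. Given a cocycle $\theta\in\Lambda W$ which is not exact, we must show that $\theta\otimes1$ is not exact in $\cN_{\epsilon_0}$.

Let $\rho:\cA\to(\Q[u,t],0)$ be the quotient by $W$ and $sW$. We first show that
\begin{equation}\label{zero}
\mbox{the differential of $\cN_\rho$ is zero.}
\end{equation}
Putting $t=t(e)$ in $\cN_\rho$ gives a complex $\Q[u]\otimes H$ which computes $H^*(j_e^*E)$. Restriction to the fibre is given by $u=0$. As $j_e^*E$ is c-split, every element of a homogeneous basis of $H$ is the constant term of a homogeneous cocycle. By induction on the degree these cocycles generate $\Q[u]\otimes H$ over $\Q[u]$. So the differential vanishes at $t=t(e)$. For $h\in H$, the element $dh\in\Q[u,t]\otimes H$ is therefore a polynomial in $t$ which vanishes on a lattice of full rank. This proves (\ref{zero}).

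Now let $\cS=(\Lambda W,d)\otimes\Q[u,u^{-1}]$. Define an algebra map $\Theta:\cA\to\cS\otimes\Lambda(\lambda,d\lambda)$ by
$$\begin{array}{ll}
\Theta(u)=u,&\Theta(sw)=u^{-1}\bigl(\Theta(dw)-d(\lambda w)\bigr),\\[3pt]
\Theta(w)=\lambda w,\qquad&\Theta(t_l)=u^{-1}(1-\lambda)a_l .
\end{array}$$
Here $\Theta(dw)$ is determined by the values of $\Theta$ on $W$. The identity $\Theta D=d\Theta$ holds on $W$ by the choice of $\Theta(sw)$. It follows on $\Lambda W$ and on the elements $Dw$, hence on $u\,sw=dw-Dw$, and hence on $sw$. It holds on $t_l$ because $\Theta(sa_l)=-u^{-1}d\lambda\,a_l$. So $\Theta$ is a map of cdgas.

Let $\Theta_0,\Theta_1:\cA\to\cS$ be its values at $\lambda=0,1$. The map $\Theta_1$ is $\epsilon_0$ followed by the inversion of $u$. The map $\Theta_0$ kills $W$ and $sW$, so it factors through $\rho$. By (\ref{zero}), $\cN_{\Theta_0}$ is the tensor product of complexes $\cS\otimes(H,0)$, in which $\theta\otimes1$ is not exact.

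The evaluations $\cN_\Theta\to\cN_{\Theta_0}$ and $\cN_\Theta\to\cN_{\Theta_1}$ are quasi-isomorphisms, as one sees by filtering by the degree in $H$. Both send $\theta\otimes1$ to $\theta\otimes1$. Thus $\theta\otimes1$ is not exact in $\cN_{\Theta_1}=\cN_{\epsilon_0}[u^{-1}]$, and so it is not exact in $\cN_{\epsilon_0}$.\eop

\section{Chains of Spheres}

The aim of this section is the following topological result.

\head{Theorem 4.1.}{\it Let $B$ be a simply connected manifold of the homotopy type of a finite complex, and $B_0$ an open neighbourhood of $b_0\in B$. There exist connected K\"ahler manifolds $X$ and $Y$, a proper holomorphic map $q:Y\to X$ with connected fibres and with a holomorphic section $o$, and a smooth map $f:Y\to B$, such that:
\begin{description}
\item[(i)] over some ball $X_0\subset X$ the map $q$ is isomorphic to the projection $X_0\times\PP^1\to X_0$, and $o(x)=(x,0)$ there;
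\item[(ii)] $f$ maps $o(X)\cup q^{-1}(X_0)$ into $B_0$;
\item[(iii)] for some finite connected CW complex $Z$ and some map $\iota:Z\to Y$, the homomorphism $(f\iota)^*:H^*(B)\to H^*(Z)$ is injective.
\end{description}}

Our families are the standard expanded degenerations of $\PP^1$ (cf.\ [Li]). Let $\mathcal H_{n,m}$ be the smooth quasi-projective variety of tuples
$$(\ell_0,\dots,\ell_n;\sigma_1,\dots,\sigma_n),\qquad \ell_j\in\PP^m,\quad\sigma_j\in{\rm Hom}(\ell_{j-1},\ell_j).$$
Write points of $\ell_j\cup\{\infty\}=\PP(\ell_j\oplus\C)$ as $z_j=[x_j:y_j]$. Let $\mathcal C_{n,m}\to\mathcal H_{n,m}$ be the projective family whose fibre consists of the $(z_0,\dots,z_n)$ with
\begin{equation}\label{chain}
y_{j-1}\,x_j=y_j\,\sigma_j(x_{j-1}),\qquad j=1,\dots,n.
\end{equation}
The fibre is a chain of spheres with one node for each $\sigma_j$ that vanishes. There are two sections, $o=(0,\dots,0)$ and $o_\infty=(\infty,\dots,\infty)$.

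If $z_{j-1}\ne\infty$, then (\ref{chain}) says that $z_j=\sigma_jz_{j-1}$. If $z_j\ne0$, it says that $1/z_{j-1}=\sigma_j/z_j$ in local trivializations. This has two consequences. First, $z_n$ identifies the part $\{z_n\ne0\}$ of each fibre with $(\ell_n\cup\{\infty\})\setminus\{0\}$. Second, $\mathcal C_{n,m}$ is smooth. Indeed it is covered by the sets $\{z_0\ne\infty\}$, $\{z_n\ne0\}$ and $\{z_{j-1}\ne0,\ z_j\ne\infty\}$. The first two are line bundles over $\mathcal H_{n,m}$. On the last, the lines, the functions $1/z_{j-1}$ and $z_j$, and the $\sigma_l$ with $l\ne j$ are local coordinates.

For a continuous map $g$ from a compact space to some $\mathcal H_{n,m}$, let $C_g$ be the pullback family. Let $C_g^-=\{|z_n|\le1\}\subset C_g$. This is a family of nodal discs, with boundary circles $S(\ell_n)$.

Define a simplicial set $\cD_n$ as follows. An $r$-simplex is a pair $(g,f)$ of continuous maps
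$$g:\Delta^r\to\bigcup_m\mathcal H_{n,m},\qquad f:C_g^-\to B,\qquad\mbox{with }f\circ o\equiv b_0.$$
Taking $\ell_n$ and the restriction of $f$ to the boundary circles gives a map $\partial$ from $\cD_n$ to the singular complex of $\cL$. We do not distinguish between spaces and their singular complexes. Adding $\ell_{n+1}=\ell_n$ and $\sigma_{n+1}={\rm id}$ does not change the discs, and defines an inclusion $\cD_n\subset\cD_{n+1}$ over $\cL$. Put $\cD=\bigcup_n\cD_n$. Its base vertex is given by $n=0$, $\ell_0=\ell_*$ and $f\equiv b_0$.

\head{Lemma 4.2.}{\it $\partial:\cD\to\cL$ is a Kan fibration.}

\pf It is enough to treat $\cD_n$. Identify the pair formed by a simplex and a horn $T$ with $(T\times I,T\times0)$. We are given $(g,f)$ over $T$, and extensions over $T\times I$ of $\ell_n$ and of the boundary loops. Choose a unitary isomorphism, equal to the identity over $T\times0$, between the extended $\ell_n$ and the pullback of $\ell_n|_T$. Extend the other lines and all $\sigma_j$ constantly in $I$, using this isomorphism for $\sigma_n$. The family of discs is then $C_g^-\times I$.

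The set $\{1/2\le|z_n|\le1\}$ is a product collar of the boundary of $C_g^-$, and it misses the section $o$. Extend $f$ constantly in $I$ outside the collar. On the collar times $I$, the map is now prescribed on three sides of the square $[1/2,1]\times I$. Extend it by retracting the square onto these sides.\eop

Let $j:\PP^\infty\to\cL$ be the restriction of $i$ to $\{b_0\}\times\PP^\infty$. The next lemma is the reason for allowing nodes.

\head{Lemma 4.3.}{\it The fibration $j^*\cD\to\PP^\infty$ is c-split.}

\pf Put $G_n=j^*\cD_n$. Its simplices are the $(g,f)$ with $f\equiv b_0$ on the boundary circles. Let $\hat f:C_g\to B$ be the extension of such an $f$ by $b_0$. The fibre $\Gamma_n\subset G_n$ is defined by $\ell_n\equiv\ell_*$.

Given $(g,f)$ in $G_n$ and a family of linear maps $\sigma:\ell_n\to\ell_*$, form $g'$ by adding $\ell_{n+1}=\ell_*$ and $\sigma_{n+1}=\sigma$. Put
$$f'(z_0,\dots,z_{n+1})=\hat f(z_0,\dots,z_n).$$
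If $|\sigma|\le1$, then $|z_{n+1}|=1$ implies $|z_n|\ge1$, so $(g',f')$ lies in $\Gamma_{n+1}$.

Taking $\sigma=0$ defines a map $\kappa:G_n\to\Gamma_{n+1}$. On $\Gamma_n$ we may also take $\sigma=\lambda\cdot{\rm id}$ with $\lambda\in[0,1]$. This gives a homotopy from $\kappa|_{\Gamma_n}$ to the inclusion $\Gamma_n\subset\Gamma_{n+1}$. Hence a class in $H_*(\Gamma_n)$ which vanishes in $H_*(G_n)$ vanishes in $H_*(\Gamma_{n+1})$. In the direct limit, $H_*(\bigcup\Gamma_n)\to H_*(\bigcup G_n)$ is injective.\eop

\pf[Proof of Theorem 4.1] Pull $\cD$ back to $\widetilde\cL$, and let $E$ be the component of the base vertex. As $\widetilde\cL$ is simply connected, $E\to\widetilde\cL$ has connected fibre. Each $j_e^*E$ is a component of $j^*\cD$, so it is c-split by Lemma 4.3. By Proposition 3.3, the map $H_*(i_0^*E)\to H_*(B)$ is onto.

Now $i_0^*E$ is the component of the base vertex in $i^*\cD$, and $H_*(B)$ has finite dimension. So some $i^*\cD_n$ has a finite connected simplicial subset which contains the base vertex and whose homology maps onto $H_*(B)$. Let $Z$ be its realization. The simplices fit together to give maps $g:Z\to\mathcal H_{n,m}$ and $f:C_g^-\to B$. The map $f$ is constant on each boundary circle. Extend it by these constants to $C_g$. Then $f\circ o\equiv b_0$, and $f\circ o_\infty:Z\to B$ is onto in homology. Over the base vertex all $\sigma_j$ are invertible and $f\equiv b_0$.

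Choose a topological embedding of $Z$ in some $\C^l$. Together with $g$ it embeds $Z$ in $\mathcal H_{n,m}\times\C^l$. Consider the proper map of K\"ahler manifolds
$$q:\mathcal C_{n,m}\times\C^l\to\mathcal H_{n,m}\times\C^l .$$
Then $q^{-1}(Z)=C_g$. Since $B$ is a manifold, $f$ extends to a neighbourhood of this compact set. Replace the extension by a close smooth approximation. By properness it is defined on $Y=q^{-1}(X)$ for a connected open neighbourhood $X$ of $Z$. If $X$ is small and $X_0$ is a small ball about the base vertex, then (i) and (ii) hold. Finally (iii) holds with $\iota=o_\infty|_Z$.\eop

\section{Compactness and Gromov--Witten Invariants}

Let $N$ be a symplectic manifold with a tame almost complex structure, and let $A\in H_2(N,\Z)$. Denote by $\Mbar(N,A)$ the space of stable maps of genus zero in the class $A$ with two marked points. Its virtual dimension is $d=\dim N+2c_1(A)-2$. Call an open subset $O\subset\Mbar(N,A)$ {\it regular} if it consists of embedded spheres with smooth domain whose linearized Cauchy--Riemann operator is onto. Such an $O$ is an oriented $d$-manifold. For moduli spaces we use \v Cech cohomology. All that we need from virtual techniques is the following.

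\head{Theorem 5.1}(the virtual fundamental class). {\it If $N$ is closed, there is a linear map $H^d(\Mbar(N,A))\to\Q$ whose composition with $H^d_c(O)\to H^d(\Mbar(N,A))$ is integration over $O$, for every regular open subset $O$.}

\medskip
Such classes go back to [FO] and [LT]; see also [Pa]. A convenient reference is [HS, Theorem 1.1], which extends [AMS, Proposition 6.1]. There $\Mbar(N,A)=\mathfrak s^{-1}(0)/G$, where $\mathfrak s$ is an equivariant section of an oriented vector bundle over an oriented manifold $\mathcal T$ with an almost free action of a compact Lie group $G$. The linear map is the product with the pullback of the Thom class by $\mathfrak s$, followed by integration over $\mathcal T/G$. Over a regular open set the action is free and $\mathfrak s$ is transverse to zero, which gives the stated property.

\head{Lemma 5.2.}{\it Let $N$ be closed or not, and let $O\subset\Mbar(N,A)$ be a nonempty connected regular open subset. Then there is a linear map $I:H_c^d(\Mbar(N,A))\to\Q$ whose composition with $H_c^d(O)\to H_c^d(\Mbar(N,A))$ is integration over $O$.}

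\pf The group $H^d_c(O)\cong\Q$ is generated by a class $\xi$ supported in a small ball $O'\subset O$. We only have to show that $\xi$ is nonzero in $H_c^d(\Mbar(N,A))$. This group is the direct limit of the groups $H_c^d(\mathcal U)$, where $\mathcal U$ is the open set of stable maps with image in a relatively compact open set $N_0\subset N$. We may assume that $O'\subset\mathcal U$.

Take $\widehat N\supset N_0\times U$ from Lemma 2.5. Stable maps to $N_0\times U$ are constant in the second factor. So $\mathcal U\times U$ is an open subset of a disjoint union of moduli spaces of $\widehat N$ of virtual dimension $d+2r$, and $O'\times U$ is regular. By Theorem 5.1, the product of $\xi$ with the generator of $H_c^{2r}(U)$ is nonzero in $H_c^{d+2r}(\mathcal U\times U)$. Hence $\xi\ne0$ in $H_c^d(\mathcal U)$.\eop

We shall not need $I$ to be independent of choices.

For the rest of this section let $V$ be g.bounded. Consider a smooth Hamiltonian fibre bundle over the interior $B$ of a compact simply connected manifold with boundary, with data $K,\tau,J^v,B_0$ as in (\ref{prod}). Take $q:Y\to X$ and $f$ from Theorem 4.1. Let $\pi:N\to Y$ be the pullback bundle, with the pullbacks of $\tau$ and $J^v$.

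Define $J$ on $N$ to be $J^v$ on the vertical spaces, and the lift of the complex structure of $Y$ on their $\tau$-orthogonal complements. Then $\pi$ is holomorphic. By (\ref{prod}), on the open sets
\begin{equation}\label{split}
X_0\times\PP^1\times V\qquad\mbox{and}\qquad Y\times(V\setminus K)
\end{equation}
we have $\tau=p^*\omega$, and $J$ is the product structure. We also have a trivialization $N|_{o(X)}=X\times V$ compatible with both products.

Replace $X$ by a relatively compact connected open subset containing $q\iota(Z)$ and a smaller ball $X_0$. Then
$$\Omega=\tau+c\,\pi^*\omega_Y$$
tames $J$ for large $c$, where $\omega_Y$ is the K\"ahler form. Let $A$ be the class of a sphere $\{x\}\times\PP^1\times\{v\}$ with $x\in X_0$. Write $\Mbar=\Mbar(N,A)$, with evaluation maps $\ev_1,\ev_2$. We have $\tau(A)=0$, $c_1(A)=2$ and $d=\dim N+2$. Define a continuous function $\delta$ on $N$ to be ${\rm dist}(v,K)$ at $(y,v)\in Y\times(V\setminus K)$, and zero elsewhere.

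\head{Lemma 5.3.}{\it Every stable map in $\Mbar$ lies over a single fibre of $q$. The oscillation of $\delta$ on its image is at most a constant $R$ independent of the map. Consequently $\ev_1:\Mbar\to N$ is proper.}

\pf The projection of a stable map $h$ to $X$ is holomorphic and null-homologous, hence constant.

The values of $\delta\circ h$ form an interval. If it is longer than $2(n+1)r_0$, choose in it $n$ values which exceed $r_0$ and differ from each other by more than $2r_0$. Choose them different from the finitely many values taken on components of the domain on which $\delta\circ h$ is constant. They give $n$ disjoint balls of radius $r_0$ in $V\setminus K$, centred on nonconstant parts of the $J_V$-holomorphic curve $p\circ h$. By Lemma 2.2 each contains $\omega$-area at least $c_0$. Now $h^*\Omega\ge0$ everywhere, and $h^*\Omega\ge(p\circ h)^*\omega$ over $Y\times(V\setminus K)$. So $nc_0\le\Omega(A)$, which bounds the oscillation.

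Since $q$ is proper and $V$ is complete, the stable maps through a compact subset of $N$ stay in a compact subset of $N$. Gromov compactness gives the last assertion.\eop

Suppose that a stable map in $\Mbar$ lies in one of the sets (\ref{split}). Its projection to $V$ has area $\tau(A)=0$, so it is constant. In particular, a stable map lying over a point of $X_0$ is constant in $V$, and comparison of $\omega_Y$-areas shows that it has degree one over $\PP^1$. Thus
$$O=\{(x,z_1,z_2,v)\in X_0\times\PP^1\times\PP^1\times V\mid z_1\ne z_2\}$$
is a connected open subset of $\Mbar$. It is regular, because the linearized operator is the standard $\bar\partial$ on the sum of $\mathcal O(2)$ and a trivial bundle. Choose $I$ as in Lemma 5.2. By Lemma 5.3 we may define the two-point invariant
$$\Phi(a,b)=I(\ev_1^*a\cup\ev_2^*b),\qquad a\in H_c^*(N),\quad b\in H^*(N),\quad \deg a+\deg b=d.$$

\head{Proposition 5.4.}{\it Let $K'=\{v\in V\mid{\rm dist}(v,K)\le R\}$. Every $\beta\in H^j(V)$ extends to a class $\tilde\beta\in H^j(N)$ which equals $p^*\beta$ on $Y\times(V\setminus K')$.}

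\pf Let $b_\beta\in H^{j+2}(N)$ be the image of $p^*\beta$ under the Gysin map of the properly embedded submanifold $X\times V=N|_{o(X)}$. By Poincar\'e duality $H^j(N)$ is the dual space of $H_c^{\dim N-j}(N)$. So there is a unique class $\tilde\beta$ with
\begin{equation}\label{ext}
\int_Na\cup\tilde\beta=\Phi(a,b_\beta)\qquad\mbox{for all }a\in H_c^{\dim N-j}(N).
\end{equation}

First let $a$ be supported in $N'=X_0\times(\PP^1\setminus\{0\})\times V$. Then $\ev_1^*a\cup\ev_2^*b_\beta$ is supported in a compact subset of $O$. On $O$ the map $\ev_2$ is transverse to $N|_{o(X)}$. The preimage of this submanifold is $\{z_2=0\}$, which $\ev_1$ maps isomorphically onto $N'$. Hence $\Phi(a,b_\beta)=\int_{N'}a\cup p^*\beta$. It follows that $\tilde\beta=p^*\beta$ on $N'$. So $\tilde\beta$ restricts to $\beta$ on one fibre, and therefore on every fibre. In particular $\tilde1=1$, as $N$ is connected.

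Next let $a$ be supported in $N''=Y\times(V\setminus K')$. By Lemma 5.3 the stable maps in $\ev_1^{-1}(N'')$ lie in $Y\times(V\setminus K)$, so they are constant in $V$. Thus $p\circ\ev_1=p\circ\ev_2$ on $\ev_1^{-1}(N'')$. Also $b_\beta=p^*\beta\cup b_1$ on $N''$. Therefore
$$\Phi(a,b_\beta)=\Phi(a\cup p^*\beta,b_1)=\int_{N''}a\cup p^*\beta,$$
where the last step is (\ref{ext}) for the class $1$. Hence $\tilde\beta=p^*\beta$ on $N''$.\eop

\section{Splitting of Hamiltonian Fibre Bundles and Rigidity of Loops with Compact Support}

\head{Theorem 6.1.}{\it Let $(V,\omega)$ be a g.bounded symplectic manifold, closed or not, and let $P\to B$ be a fibre bundle with fibre $V$ and structure group $\Ham^c(V,\omega)$ over a connected CW complex.
\begin{description}
\item[(i)] The homomorphism $H_*(V,\Q)\to H_*(P,\Q)$ is injective. The rational Leray--Serre spectral sequence degenerates at $E^2$, and
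$$H_*(P,\Q)\cong H_*(B,\Q)\otimes H_*(V,\Q).$$
\item[(ii)] If $B$ is finite, there is a compact set $K'\subset V$ such that every $\beta\in H^*(V,\Q)$ extends to a class on $P$ which equals $p^*\beta$ on $B\times(V\setminus K')$.
\end{description}}

We state the consequences before giving the proofs. Let $\phi$ be a loop of diffeomorphisms supported in a compact set, and $c$ a locally finite cycle. The chain swept out by $c$ under $\phi$, minus the one swept out under the constant loop, is a finite cycle. This defines the variation
$${\rm var}_\phi:H^{lf}_*(V)\to H_{*+1}(V).$$
It depends only on the class of $\phi$ in $\pi_1({\rm Diff}^c(V))$, and on finite cycles it is $\partial_\phi$.

\head{Corollary 6.2.}{\it Let $(V,\omega)$ be g.bounded. For every loop $\phi$ in $\Ham^c(V,\omega)$ we have ${\rm var}_\phi=0$, and hence $\partial_\phi=0$. Moreover the action $H_k(\Ham^c(V,\omega))\otimes H_*(V)\to H_{*+k}(V)$ is zero for all $k>0$.}

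\medskip
This contains [Lu1, Theorem 6.1]. For closed $V$ it is known from [Mc] and [LM]. As in [LMP] and [Lu1, Corollary 6.2], one deduces a rigidity statement. In our version the homotopy has compact support, and nothing is assumed about the second form.

\head{Corollary 6.3.}{\it Let $\omega_1$ be a g.bounded symplectic form on $V$ and $\omega_2$ any symplectic form on $V$. If a loop in ${\rm Symp}^c(V,\omega_2)$ is homotopic in ${\rm Diff}^c(V)$ to a loop in $\Ham^c(V,\omega_1)$, then it is homotopic in ${\rm Symp}^c(V,\omega_2)$ to a loop in $\Ham^c(V,\omega_2)$.}

\medskip
The first part of the next corollary extends the equivariant formality of Hamiltonian actions of compact Lie groups to all groups. The second answers a question of [LM, \S1.5].

\head{Corollary 6.4.}{\it Let $(V,\omega)$ be closed.
\begin{description}
\item[(i)] If a topological group $G$ acts on $V$ through a continuous homomorphism to $\Ham(V,\omega)$, then $H_G^*(V)\cong H^*(BG)\otimes H^*(V)$ as $H^*(BG)$-modules.
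\item[(ii)] Let $P$ be a Hamiltonian fibre bundle with fibre $V$ over a finite connected complex. An automorphism of $P$ which covers the identity and is Hamiltonian on each fibre acts as the identity on $H^*(P)$.
\end{description}}

\pf[Proof of Theorem 6.1] Homology and its spectral sequence are direct limits over the finite subcomplexes of $B$, so we may assume that $B$ is finite. The structure group is path connected, so $P$ is trivial over every loop. It therefore extends over finitely many two-cells which kill $\pi_1(B)$. It suffices to prove both parts for the extended bundle. Passing to a regular neighbourhood in a Euclidean space, we reach the situation of \S5.

Let $P_Z$ be the pullback of $P$ by $f\iota:Z\to B$. By Proposition 5.4 it is c-split. By Theorem 4.1(iii) and Lemma 2.4, $P$ is c-split. The Leray--Hirsch theorem gives the rest of (i).

For (ii), put $V'=V\setminus K'$ with $K'$ as in Proposition 5.4, and let $L\subset H^*(V')$ be the image of $H^*(V)$. The classes $\tilde\beta$ of that proposition generate $H^*(P_Z)$ over $H^*(Z)$. Hence the image of $H^*(P_Z)$ in $H^*(Z)\otimes H^*(V')$ is $H^*(Z)\otimes L$. Since $H^*(B)$ injects into $H^*(Z)$, the image of $H^*(P)$ in $H^*(B)\otimes H^*(V')$ lies in $H^*(B)\otimes L$.

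So an arbitrary extension of $\beta$ to $P$ restricts on $B\times V'$ to
$$1\otimes\beta|_{V'}+\sum_l\theta_l\otimes\beta_l|_{V'},$$
where $\theta_l\in H^{>0}(B)$, $\beta_l\in H^*(V)$ and $\deg\beta_l<\deg\beta$. By induction on the degree, each $\beta_l$ has an extension $\hat\beta_l$ of the required kind. Subtracting $\sum_l\theta_l\hat\beta_l$ gives one for $\beta$.\eop

\pf[Proof of Corollary 6.2] Apply Theorem 6.1(ii) to $P_\phi=(D^+\times V)\cup(D^-\times V)$. Let $c$ be a locally finite cycle, and $c_0$ the finite chain formed by those of its simplices which meet $K'$. Then $\partial c_0$ lies in $V\setminus K'$. Orient $D^\pm$ as parts of $S^2$. The boundary of $D^+\times c_0+D^-\times c_0$ is the sum of $S^2\times\partial c_0$ and a cycle in $D^-\times V$ representing $\pm{\rm var}_\phi(c)$. So for every $\beta\in H^*(V)$,
$$\langle\beta,{\rm var}_\phi(c)\rangle=\pm\langle p^*\beta,S^2\times\partial c_0\rangle=0 .$$

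For the second assertion, a map from a finite complex $T$ to $\Ham^c(V,\omega)$ defines a bundle $P$ over the suspension of $T$. The action and the projection $T\times V\to V$ become homotopic in $P$. By Theorem 6.1(i) they induce the same map in homology.\eop

\pf[Proof of Corollary 6.3] Let $\psi$ be the loop. By Corollary 6.2, ${\rm var}_\psi=0$. The flux of $\psi$ is a class in $H^1_c(V,\R)$ whose value on a locally finite one-cycle $c$ is $\pm\langle[\omega_2],{\rm var}_\psi(c)\rangle$. So the flux is zero. A loop with zero flux is homotopic to a Hamiltonian loop with compact support ([McSa, Theorem 10.12 and Exercise 10.13]).\eop

\pf[Proof of Corollary 6.4] For (i), apply Theorem 6.1 to the Borel construction over a CW model of $BG$, and then the Leray--Hirsch theorem. For (ii), the mapping torus $P'$ of the automorphism is a Hamiltonian fibre bundle over $B\times S^1$. It is c-split, so $H^*(P')\to H^*(P)$ is onto by the Leray--Hirsch theorem. Every class in the image is fixed by the automorphism.\eop

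\head{Remark 6.5.}The supports must be compact. A circle of translations of $T^n$ lifts to a Hamiltonian loop on the g.bounded manifold $T^*T^n$, and $\partial_\phi[pt]\ne0$. This loop preserves the unit disc bundle, so [Lu1, Proposition 6.16] needs a condition on the loop at the boundary. For a compact symplectic manifold with convex contact type boundary, Theorem 6.1(i) does hold if the Hamiltonians are supported in the interior: apply it to the completion.

\head{Remark 6.6.}Theorem 6.1 fails with coefficients in $\Z/n$ for every prime $n$, by the familiar example of a nontrivial Brauer class. Map $S^2\cup_ne^3$ to $BPU(n)$ by an isomorphism on $\pi_2=\Z/n$, and let $P$ be the associated $\PP^{n-1}$-bundle. The total space of the universal bundle is $BU(n-1)$. Comparing homotopy sequences gives $H_2(P,\Z)=\Z$, and shows that a line in the fibre is $n$ times the generator. Its class therefore vanishes modulo $n$.

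\appendix
\section*{Appendix}

We show that some condition at infinity is needed in Theorem 6.1, already for loops. We use the familiar device of cutting off a loop of contactomorphisms in a symplectization, and apply it along a nonseparating contact hypersurface (compare [ABW]).

\head{Theorem A.}{\it There are a connected open symplectic six-manifold $(V,\omega)$ with $\pi_2(V)=0$ and a loop $\phi$ in $\Ham^c(V,\omega)$ such that $\partial_\phi:H_2(V,\Q)\to H_3(V,\Q)$ is not zero.}

\pf Choose a smooth map $g:[0,1]^3\to SU(2)$ which is the identity matrix near the boundary and has degree one. The path $r\mapsto g_{r,s,t}$ is generated by a quadratic Hamiltonian $H_{r,s,t}$ on $\C^2$. Let $\chi$ be a smooth function of $|z|$ which is $0$ for $|z|\le1$ and $1$ for $|z|\ge2$. Let $\psi^r_{s,t}$ be the flow of $\chi H_{r,s,t}$. It preserves $|z|$. The maps $\psi_{s,t}=\psi^1_{s,t}$ are supported in the shell $\Sigma_0=\{1\le|z|\le2\}$, and are the identity for $(s,t)$ near the boundary of the square. We regard $s,t$ as points of $S^1=\R/\Z$.

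Let $\alpha$ be the radial Liouville form, and define Hamiltonian vector fields by $i_\xi d\alpha=-dH$. Then $L_\xi\alpha=d(\alpha(\xi)-H)$, and $\alpha(\xi)=H$ wherever $H$ is quadratic. Hence
$$\psi_{s,t}^*\alpha=\alpha+dS_{s,t},\leqno({\rm A}.1)$$
where $S_{s,t}$ is supported in $\Sigma_0$ and vanishes for $(s,t)$ near the boundary of the square.

Fix $z_0\in S^3$. The map $(\rho,r,s,t)\mapsto\rho^{-1}\psi^r_{s,t}(\rho z_0)$ from $[1,2]\times[0,1]^3$ to $S^3$ is constant on all faces except $\rho=2$ and $r=1$. On the face $\rho=2$ it is $g_{r,s,t}z_0$. Therefore
$$(\rho,s,t)\mapsto\rho^{-1}\psi_{s,t}(\rho z_0)\quad\mbox{has degree }\pm1.\leqno({\rm A}.2)$$

Let $\Sigma=\{1/2<|z|<3\}$. Take an embedded circle $\gamma\subset\C^2$ containing the segment $\{\rho z_0\mid 1/4\le\rho\le4\}$, and a thin open tube $T$ around it. Form $V_0$ from the disjoint union of $\Sigma$ and $T$ by gluing them only along the component of $\Sigma\cap T$ which meets this segment. That component is closed in $\Sigma\cap T$, so $V_0$ is Hausdorff. It is homotopy equivalent to $S^3\vee S^1$. It immerses in $\C^2$, and we pull $\alpha$ back to it. Extend $\psi_{s,t}$ by the identity and $S_{s,t}$ by zero. In $V_0$ the circle $\gamma$ crosses $\Sigma_0$ exactly once. So by (A.2) the map
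$$S^1\times S^1\times\gamma\to V_0,\qquad(s,t,v)\mapsto\psi_{s,t}(v)\leqno({\rm A}.3)$$
represents $\pm[S^3]\ne0$.

Let $V=V_0\times T^2$, with coordinates $(s,y)$ on $T^2$ and with $\omega=d\alpha+dy\wedge ds$. Then $\pi_2(V)=0$. Regard $S_t(v,s)=S_{s,t}(v)$ as a function on $V_0\times S^1$. By (A.1), the pullback of $\alpha$ under $(v,s)\mapsto\psi_{s,t}(v)$ is $\alpha+dS_t+F_t\,ds$, for a function $F_t$ supported in $\Sigma_0\times S^1$. Define
$$\phi_t(v,s,y)=(\psi_{s,t}(v),\,s,\,y-F_t(v,s)).$$
This is a loop with compact support. On the cover where $y$ is real it satisfies $\phi_t^*(\alpha+y\,ds)=\alpha+y\,ds+dS_t$. Let $\xi_t$ be its generating vector field, so that $ds(\xi_t)=0$. Differentiating in $t$ shows that $\phi$ is generated by the Hamiltonian $\alpha(\xi_t)-\dot S_t\circ\phi_t^{-1}$, which is a function on $V$ with compact support. Finally, the projection to $V_0$ of $\partial_\phi[\gamma\times S^1\times\{0\}]$ is, up to sign, the nonzero class (A.3).\eop

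\begin{thebibliography}{McSa}\small

\bibitem[AMS]{AMS} M. Abouzaid, M. McLean and I. Smith, Complex cobordism, Hamiltonian loops and global Kuranishi charts, arXiv:2110.14320.

\bibitem[ABW]{ABW} P. Albers, B. Bramham and C. Wendl, On non-separating contact hypersurfaces in symplectic 4-manifolds, Algebr. Geom. Topol. 10 (2010).

\bibitem[AB]{AB} M. Atiyah and R. Bott, The moment map and equivariant cohomology, Topology 23 (1984).

\bibitem[BP]{BP} S. Bai and D. Pomerleano, Equivariant formality in complex-oriented theories, arXiv:2405.05821.

\bibitem[BPX]{BPX} S. Bai, D. Pomerleano and G. Xu, Cohomological splitting over rationally connected bases, arXiv:2406.00931.

\bibitem[BX]{BX} S. Bai and G. Xu, A new transversality condition on orbifolds and integer-valued Gromov--Witten type invariants, arXiv:2201.02688.

\bibitem[Bl]{Bl} A. Blanchard, Sur les vari\'et\'es analytiques complexes, Ann. Sci. \'Ecole Norm. Sup. 73 (1956).

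\bibitem[BG]{BG} A. K. Bousfield and V. K. A. M. Gugenheim, On PL de Rham theory and rational homotopy type, Mem. Amer. Math. Soc. 179 (1976).

\bibitem[BMO]{BMO} A. Braverman, D. Maulik and A. Okounkov, Quantum cohomology of the Springer resolution, Adv. Math. 227 (2011).

\bibitem[FHT]{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, Rational Homotopy Theory, Grad. Texts in Math. 205, Springer, 2001.

\bibitem[FO]{FO} K. Fukaya and K. Ono, Arnold conjecture and Gromov--Witten invariant, Topology 38 (1999).

\bibitem[Go]{Go} T. Goodwillie, Cyclic homology, derivations, and the free loopspace, Topology 24 (1985).

\bibitem[GLS]{GLS} V. Guillemin, E. Lerman and S. Sternberg, Symplectic Fibrations and Multiplicity Diagrams, Cambridge Univ. Press, 1996.

\bibitem[Ha]{Ha} S. Haller, A remark on the c-splitting conjecture, Rend. Circ. Mat. Palermo (2) Suppl. 72 (2004), 127--133.

\bibitem[HS]{HS} A. Hirschi and M. Swaminathan, Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory, arXiv:2212.11797.

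\bibitem[HW]{HW} W. Hu and P. Wu, One-cycles on rationally connected varieties, arXiv:2612.01264.

\bibitem[Hy]{Hy} C. Hyvrier, A product formula for Gromov--Witten invariants, J. Symplectic Geom. 10 (2012).

\bibitem[Ki]{Ki} F. Kirwan, Cohomology of Quotients in Symplectic and Algebraic Geometry, Princeton Univ. Press, 1984.

\bibitem[LM]{LM} F. Lalonde and D. McDuff, Symplectic structures on fiber bundles, Topology 42 (2003); arXiv:math/0010275.

\bibitem[LMP]{LMP} F. Lalonde, D. McDuff and L. Polterovich, Topological rigidity of Hamiltonian loops and quantum homology, Invent. Math. 135 (1999).

\bibitem[Li]{Li} J. Li, Stable morphisms to singular schemes and relative stable morphisms, J. Differential Geom. 57 (2001).

\bibitem[LT]{LT} J. Li and G. Tian, Virtual moduli cycles and Gromov--Witten invariants of general symplectic manifolds, in Topics in Symplectic 4-Manifolds, International Press, 1998.

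\bibitem[Lu1]{Lu1} G. Lu, Gromov--Witten invariants and rigidity of Hamiltonian loops with compact support on noncompact symplectic manifolds, arXiv:math/9905074.

\bibitem[Lu2]{Lu2} G. Lu, Virtual moduli cycles and Gromov--Witten invariants of noncompact symplectic manifolds, Comm. Math. Phys. 261 (2006); arXiv:math/0306255.

\bibitem[Mc]{Mc} D. McDuff, Quantum homology of fibrations over $S^2$, Internat. J. Math. 11 (2000).

\bibitem[McSa]{McSa} D. McDuff and D. Salamon, Introduction to Symplectic Topology, 2nd ed., Oxford Univ. Press, 1998.

\bibitem[NR]{NR} M. S. Narasimhan and S. Ramanan, Existence of universal connections, Amer. J. Math. 83 (1961).

\bibitem[Pa]{Pa} J. Pardon, An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves, Geom. Topol. 20 (2016).

\bibitem[Se]{Se} P. Seidel, $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings, Geom. Funct. Anal. 7 (1997).

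\bibitem[Sik]{Sik} J.-C. Sikorav, Some properties of holomorphic curves in almost complex manifolds, in Holomorphic Curves in Symplectic Geometry, Progr. Math. 117, Birkh\"auser, 1994.

\bibitem[VB]{VB} M. Vigu\'e-Poirrier and D. Burghelea, A model for cyclic homology and algebraic $K$-theory of 1-connected topological spaces, J. Differential Geom. 22 (1985).

\end{thebibliography}

\end{document}
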